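\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\tS}{\widetilde S}
\newcommand{\flip}{2\leftrightarrow2}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Triple diagrams from disks to surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

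\begin{abstract}
  D.~Thurston proved that the minimal triple diagrams in a disk with a
  given connectivity are connected by $\flip$ moves, and conjectured
  that the graph of moves extends to a contractible complex with
  prescribed cells. We prove this conjecture, and extend it from the
  disk to every compact oriented surface, as long as the closed strands
  are primitive. We also characterize the minimal diagrams on a
  surface. The main tool is the curve shortening flow.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Curves on a surface can usually be drawn with the fewest possible
crossings in many ways. If the curves are primitive and no two are
parallel, any two such drawings differ by Reidemeister~III moves. There
is a geometric reason: curves can be shortened without adding
crossings, and shortening takes every drawing to the same geodesics
\cite{HS,dGS}.

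By dualizing domino tilings, Thurston \cite{Thu} found a similar theory
for oriented curves in a disk that cross three at a time. Shortening
looks useless here, since it breaks up the triple points at once. We
will see that the triple points can be put back, by a sequence of
contractible choices. This takes Thurston's theorem from the disk to
all surfaces, and from connectedness to contractibility.

Throughout, $S$ is a compact connected oriented surface other than the
sphere, $\tS$ is its universal cover, and $\Gamma$ is the deck group.

\begin{definition}
  A \emph{curve system} on $S$ is a non-empty finite collection of
  piecewise smooth oriented arcs and loops, called \emph{strands},
  together with a \emph{height function}~$h$. The arcs have distinct
  endpoints on $\partial S$, and the strands otherwise avoid
  $\partial S$. The height is an integer on each complementary region.
  It is larger by~$1$ on the left of a strand than on the right, and it
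  is $0$ or~$1$ along $\partial S$.

  A homotopy of the strands, fixing the endpoints, carries $h$ with it:
  the height of a point changes by $\pm1$ when a strand sweeps over it.
  A homotopy class of curve systems is a \emph{connectivity}. It is
  \emph{primitive} if no loop is null-homotopic or a proper power.
\end{definition}

In a disk, a primitive connectivity is a matching of alternating in-
and out-endpoints. (On the sphere there would be none.) The basic
example is the connectivity $(n,k)$, for odd $k$ with $1\le k\le 2n-1$,
in which each of $n$ arcs ends $k$ steps counterclockwise from where it
starts.

\begin{definition}
  A \emph{triple diagram} is a smooth curve system whose multiple
  points are all transverse triple points, and whose regions all have
  height~$1$ (\emph{white}) or~$0$ (\emph{black}). It is \emph{minimal}
  if it has the fewest triple points in its connectivity.

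  A curve system is \emph{taut} if the lifts of its strands to $\tS$
  are embedded arcs or lines, and no two lifts have a \emph{parallel
  bigon}, that is, two common points that occur in the same order on
  both.
\end{definition}

\begin{theorem}\label{thm:generate}
  Every primitive connectivity contains a taut triple diagram.
\end{theorem}

The connectivities $(4,3)$ and $(4,5)$ each have two minimal diagrams.
A \emph{$\flip$ move} replaces one by the other inside a disk in~$S$.

\begin{theorem}\label{thm:flip}
  On any surface, two minimal triple diagrams with the same primitive
  connectivity are related by isotopy and $\flip$ moves.
\end{theorem}

To describe the relations among these moves, the relations among those,
and so on, we let more strands meet at a point.

\begin{definition}
  A vertex has \emph{type $(n,k)$} if the strands in a small disk around
  it have connectivity $(n,k)$. A \emph{coarse diagram} is a taut curve
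  system with heights $0$ and~$1$ and finitely many multiple
  points~$v$, each of some type $(n_v,k_v)$ with $3\le k_v\le 2n_v-3$.
  Its \emph{dimension} is $d=\sum_v(n_v-3)$.

  Let $\cD$ be the set of isotopy classes of coarse diagrams with a
  given connectivity, where $D\le D'$ if $D'$ is obtained from $D$ by
  collapsing disjoint disks to points.
\end{definition}

On the torus, the diagrams in $\cD$ also carry a labelling of their
lifts, described in Section~\ref{sec:boxes}. On the other surfaces this
labelling is unique and can be ignored. Our main result is the
following.

\begin{theorem}\label{thm:contractible}
  For every primitive connectivity on any surface, the poset $\cD$ is
  contractible. There is a contractible CW complex $X$ with one cell of
  dimension $d(D)$ for each $D\in\cD$. The cells of the diagrams
  $D'<D$ form a subcomplex, and the cell of $D$ is attached by a
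  homotopy equivalence from $S^{d(D)-1}$ to this subcomplex.
\end{theorem}

The vertices of $X$ are the taut triple diagrams and its edges are
$\flip$ moves. Its 2-cells are squares of commuting moves, together
with the pentagons and decagons of the connectivities $(5,k)$. For the
disk, the existence of such a contractible complex is the general
conjecture that closes \cite[Section~5.3]{Thu}.

Theorems~\ref{thm:generate} and~\ref{thm:contractible} are proved in
Section~\ref{sec:complex}, after two preparations. In
Section~\ref{sec:straighten} we contract the space of all smooth taut
systems, with no condition on heights. In Section~\ref{sec:flatten} we
bring the heights back to $0$ and~$1$. Theorem~\ref{thm:flip} then
follows from our last result, proved in Section~\ref{sec:minimal}.

\begin{theorem}\label{thm:minimal}
  A triple diagram with primitive connectivity is minimal if and only
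  if it is taut.
\end{theorem}

\begin{remark}
  Theorem~\ref{thm:flip} is false without primitivity. Already on the
  torus, the cyclic order of parallel loops of different multiplicities
  is a further invariant \cite{GG}.
\end{remark}

\subsection*{History}
For the disk, Theorems~\ref{thm:generate}, \ref{thm:flip}
and~\ref{thm:minimal} are due to Thurston \cite{Thu} and, in the
language of plabic graphs, to Postnikov \cite{Pos06}. We use the disk
case of Theorems~\ref{thm:generate} and~\ref{thm:minimal} below.
Balitskiy and Wellman \cite{BW} proved that the complex for the disk is
simply connected, which is \cite[Conjecture~21]{Thu}. In higher
dimensions, Olarte and Santos \cite{OS} answered a question of
Postnikov \cite{Pos18} by a theorem that amounts to
Proposition~\ref{prop:sphere} below. It concerns the connectivities
$(n,k)$, and says that the boundary of a single cell is a homotopy
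sphere.

Beyond the disk, Theorem~\ref{thm:flip} was proved for the torus by
Goncharov and Kenyon \cite{GK}, and Galashin and George \cite{GG}
treated non-primitive loops there. Goncharov \cite{Gon} treated ideal
webs, whose strands run around punctures or boundary points (see also
\cite{Liao}), and described the classification on an arbitrary surface
as a wild problem. Bocklandt \cite{Boc} surveys the subject. As far as
we know, Theorem~\ref{thm:contractible} is new for the disk, and even
Theorem~\ref{thm:flip} is new for closed surfaces of genus at least
two.

Several ideas are borrowed. Lemma~\ref{lem:collapse} extends
\cite[Lemma~15]{Thu}. The lowering operation of
Section~\ref{sec:flatten} is modelled on the passage between
consecutive slices of a zonotopal tiling in \cite{Gal,BW,OS}. The area
count in Section~\ref{sec:minimal} was suggested by the resonance
criterion of Kodama and Williams \cite{KW} and the membranes of Lam and
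Postnikov \cite{LP}.

\section{Collapsing boxes}
\label{sec:boxes}

We begin with a more robust test for parallel bigons. Let $c$ and $c'$
be properly embedded oriented arcs or lines in $\tS$, meeting in a
discrete set of interior points. A \emph{lune} is a component of the
complement of $c\cup c'$ that lies to the left of one curve and to the
right of the other, and whose closure is compact and misses
$\partial\tS$.

\begin{lemma}\label{lem:lune}
  The curves $c$ and $c'$ have a parallel bigon if and only if they
  have a lune.
\end{lemma}

\begin{proof}
  If there is a parallel bigon, then some two common points $x,y$ that
  are consecutive on~$c$ occur in the same order on~$c'$. The segments
  of $c$ and $c'$ from $x$ to $y$ bound a disk~$\Omega$. The rest of
  $c'$ does not meet $\partial\Omega$ and runs to the boundary or to
  infinity, so it lies outside~$\Omega$. Thus $\Omega$ is on one side
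  of~$c'$, say the right, and then it is on the left of the segment
  of~$c$. The complementary component inside $\Omega$ along that segment
  is a lune.

  Conversely, the boundary of a lune can be traversed going forward
  along $c$ and backward along~$c'$. Without a parallel bigon, each
  step of this closed walk would lead to a common point later on~$c$,
  which is impossible.
\end{proof}

Consider a curve system with embedded lifts and finitely many multiple
points. These points are its \emph{vertices}, and they cut the strands
into \emph{edges}. A loop without vertices is a single edge.

\begin{definition}
  A \emph{box} is a closed disk in the interior of $S$, with boundary
  transverse to the strands and missing the vertices, such that
  \begin{itemize}
  \item a lift of the disk meets at least two lifts of strands, each in
    a single arc; and
  \item no two of these arcs are \emph{parallel}, meaning that their
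    ends have the cyclic order in, in$'$, out$'$, out.
  \end{itemize}
  The system is a \emph{diagram} if a small disk around each vertex is
  a box.
\end{definition}

Collapsing disjoint boxes to points turns a diagram into a diagram. If
the ends of a box alternate in and out, the box has a connectivity
$(n,k)$. Indeed, suppose that the arc entering at position $p$ leaves
$k_p$ steps later. If $k_{p+2}<k_p$, it is parallel to the next arc. So
$k_p$ never decreases as $p$ goes around, and is constant.

\begin{lemma}\label{lem:collapse}
  Let $N$ be obtained from a diagram $M$ by collapsing disjoint boxes.
  Then $M$ is taut if and only if $N$ is taut and no box contains a
  parallel bigon.
\end{lemma}

\begin{proof}
  We may assume that no box contains a parallel bigon. Let $U$ be the
  set of points to the left of a lift $c$ and to the right of a
  lift~$c'$, and let $\Delta$ be a lifted box. If $\Delta$ meets both
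  lifts, then $U\cap\partial\Delta$ is a single interval, because the
  two arcs are not parallel. By Lemma~\ref{lem:lune} in~$\Delta$, every
  component of $U\cap\Delta$ reaches this interval, so $U\cap\Delta$ is
  connected. If $\Delta$ does not meet both lifts, then $U\cap\Delta$ is
  empty, a half-disk, or all of~$\Delta$. So collapsing neither creates
  nor destroys lunes, and Lemma~\ref{lem:lune} applies.
\end{proof}

Next we label the lifts. Two lifts of loops are \emph{companions} if
they have the same stabilizer in $\Gamma$ and the same generator moves
both forward. Fix a primitive connectivity, and a representative $A_0$
with embedded lifts and disjoint companions; curves close to geodesics,
as in Section~\ref{sec:straighten}, will do. Let $E$ be the
$\Gamma$-set of its lifts and $h_0$ its height.

A \emph{marked system} is a family $(c_i)_{i\in E}$ of properly
embedded oriented curves in $\tS$ with $c_{gi}=gc_i$. We require that
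$c_i$ have the same endpoints as~$i$, or be moved forward by the same
generator, and that companions be disjoint and in the same
left-to-right order as in~$A_0$. A marked system is equivariantly
homotopic to $A_0$, and the homotopy gives it the height
\begin{equation}\label{eq:height}
  h=h_0+\sum_{i\in E}\bigl(1_{L(c_i)}-1_{L(i)}\bigr),
\end{equation}
where $L$ denotes the left side. The sum is locally finite.

Every taut system of our connectivity has a marking for which
\eqref{eq:height} is its height. Its companions are disjoint, since a
common point and its translate would form a parallel bigon. A homotopy
from $A_0$ labels the lifts so that \eqref{eq:height} holds. If $S$ is
not the torus, each class of companions is finite, and sorting its
labels does not change the sum; this gives the only marking. On the
torus each class is ordered like~$\ZZ$. Any order-preserving labelling
gives the height up to a constant, and shifting the labels in one class
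by a step changes that constant by~$\pm1$.

Let $\cM$ be the category of marked taut diagrams and collapses. A
morphism $\phi\colon M\to N$ is an equivariant map of $\tS$ onto itself
that fixes the boundary, takes each $c_i$ to the curve with the same
label, collapses the lifts of some disjoint boxes, and is otherwise
injective. Each edge $e$ of the lift of $N$ comes from part of an edge
$\phi^*e$ of the lift of~$M$, and we identify morphisms with the
same~$\phi^*$. By using small disks, we may always suppose that every
vertex of $N$ comes from a box.

\begin{lemma}\label{lem:poset}
  There is at most one morphism between two coarse diagrams, and its
  boxes are unique up to isotopy. So the full subcategory of coarse
  diagrams is equivalent to the poset~$\cD$. For $D\in\cD$ we have
  \[
    \cD_{\le D}\cong\prod_v\cD(n_v,k_v),
  \]
  where $\cD(n,k)$, the poset for the connectivity $(n,k)$, is finite.
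\end{lemma}

\begin{proof}
  Three lifts in a taut diagram share at most one vertex: given two
  common vertices, two of the three would visit them in the same order.
  So $\cD(n,k)$ is finite, and a morphism of coarse diagrams is
  determined on vertices. When $3\le k\le2n-3$, consecutive arcs of
  $(n,k)$ have interleaved ends. Hence the diagram in each box is
  connected, and each of its arcs contains a vertex. This determines
  $\phi^*$, and shows that each box is a regular neighborhood of a
  known subgraph, with the enclosed regions filled in. Finally, by
  Lemma~\ref{lem:collapse}, the vertices of $D$ can be replaced
  independently by arbitrary coarse diagrams of their types.
\end{proof}

\section{Straightening curves}
\label{sec:straighten}

A \emph{direct tangency} is a point where two lifts have the same unit
tangent vector. Let $\cA$ be the space, with the $C^\infty$ topology,
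of smooth marked taut systems that are transverse to $\partial S$ and
have finitely many vertices and no direct tangency. Its points are
diagrams.

\begin{proposition}\label{prop:straighten}
  The space $\cA$ is non-empty and weakly contractible.
\end{proposition}

We use the curve shortening flow, which moves a curve by its curvature
vector and depends continuously on the initial curve. Besides the
maximum principle, we need two facts about it.
\begin{itemize}
\item (Grayson \cite{Gray}.) In a complete surface where compact sets
  have compact convex hulls, a smooth embedded essential closed curve
  flows for all time and stays embedded, and its curvature tends
  uniformly to zero.
\item (Angenent \cite{Ang88,Ang91}.) Two distinct solutions, or two
  branches of one, have isolated intersections at positive times. The
  number of intersections does not increase, and a tangency at a
  positive time is the limit of at least two intersection points at
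  earlier times.
\end{itemize}

\begin{proof}
  We first turn arcs into loops. Choose disjoint intervals of
  $\partial S$, the \emph{gates}, one around each endpoint. Let
  $\widehat S$ be the double of $S$ along the gates, or $S$ itself if
  there are no arcs. Then $\chi(\widehat S)\le0$. Give $\widehat S$ a
  metric of curvature $-1$ or~$0$ with geodesic boundary, symmetric
  under the reflection. We now let endpoints slide inside their gates,
  and require each arc to have a smooth double. In a compact family the
  strands are disjoint near the boundary, so these changes are achieved
  by isotopies in a collar and do not affect the weak homotopy type
  of~$\cA$.

  The universal cover of $\widehat S$ is a convex subset of the
  hyperbolic or Euclidean plane, made of copies of $\tS$ glued along
  gates in the pattern of a tree. Repeated reflection therefore extends
  each lifted arc to an embedded line. Every $c_i$ is now an embedded
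  line invariant under a translation; let $\ell_i$ be its axis, chosen
  equivariantly in the Euclidean case.

  \smallskip\noindent\textbf{Step 1. The flow preserves $\cA$.}
  Apply Grayson's theorem to $c_i$ in the quotient of the plane by its
  translation. The curves flow equivariantly for all time and stay
  embedded and symmetric. Geodesics are stationary, so the curves never
  reach the boundary and gain no intersections with the gates. Thus we
  have a marked system at every time, with finitely many vertices.

  In the absence of direct tangencies, tautness is locally constant in
  time. To see this, take tiny boxes around the vertices at one time.
  At nearby times they are still boxes, containing all the vertices,
  and the collapsed diagrams are isotopic. For any two arcs in such a
  box, some linear coordinate increases along one and decreases along
  the other, so the box contains no parallel bigon. Now use
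  Lemma~\ref{lem:collapse}.

  Suppose that a direct tangency first appears at time $t_0>0$. The
  system is taut before~$t_0$. But just before $t_0$ the two lifts meet
  twice near the point of tangency, and these two points form a
  parallel bigon. So no direct tangency appears.

  \smallskip\noindent\textbf{Step 2. Compact families become nearly
  straight.}
  Consider the following condition on $c_i$: it meets exactly once each
  geodesic that crosses $\ell_i$ at an angle of at least~$\epsilon$,
  and, in the hyperbolic case, it lies within distance $\epsilon$
  of~$\ell_i$. Since the curvature tends to zero, each initial curve has
  a neighborhood on which the condition holds at some time. It then
  holds at all later times, by Angenent's theorem and the convexity of
  the $\epsilon$-neighborhood. So for a compact family it eventually
  holds for all curves at once.

  Given $\eta>0$, this condition for small $\epsilon$ makes $c_i$ the
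  normal graph over $\ell_i$ of a function $u_i$ with $|u_i'|<\eta$.
  Indeed, near a steeper point there would be a secant geodesic that
  meets $c_i$ twice and crosses $\ell_i$ at an angle greater
  than~$\epsilon$.

  \smallskip\noindent\textbf{Step 3. Nearly straight systems form a
  convex set.}
  Let $\cC$ be the set of marked systems given by graphs with
  $|u_i'|<\eta$ and, in the hyperbolic case, $|u_i|<\eta$. Symmetry and
  equivariance are linear conditions on the~$u_i$. Avoiding the
  boundary and keeping companions in order are linear inequalities.
  So $\cC$ is convex, and suitable constants show that it is non-empty.

  In the hyperbolic case, there are only finitely many orbits of pairs
  of nearby axes, and distinct axes are never asymptotic. So for small
  $\eta$, two lifts with different axes meet at most once, and
  transversely. The same holds for non-parallel axes in the Euclidean
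  case. Any other two lifts are either companions, and so disjoint, or
  graphs over one line with opposite orientations. Hence a member of
  $\cC$ has no direct tangency or parallel bigon. It lies in $\cA$
  provided that the differences of these opposite graphs have isolated
  zeros. By jet transversality, this holds throughout a generic
  finite-dimensional family.

  In particular $\cA$ is non-empty. A sphere in $\cA$ flows into
  $\cA\cap\cC$ and bounds a ball in~$\cC$, and a perturbation of the
  interior puts the ball in~$\cA$.
\end{proof}

\section{Flattening diagrams}
\label{sec:flatten}

For $a\le0<b$, let $\cM[a,b]$ be the full subcategory of diagrams whose
heights lie in $[a,b]$. We write $|\cdot|$ for the classifying space.

\begin{proposition}\label{prop:flatten}
  The inclusion of the coarse diagrams, $|\cD|\to|\cM[a,b]|$, has a
  left homotopy inverse.
\end{proposition}

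We will remove the regions of height $b$, which we call \emph{top
regions}. A top region lies to the left of each edge on its boundary;
these edges are its \emph{sides}. A \emph{cap} is a corner of a top
region whose two edges belong to the same lift.

\begin{lemma}\label{lem:caps}
  There is a functor retracting $\cM[a,b]$ onto the full subcategory
  $\cM^\flat$ of diagrams without caps.
\end{lemma}

\begin{proof}
  At each cap, push the strand off the vertex into the top region, and
  forget vertices left with fewer than two strands. The result
  $M^\flat$ is a taut diagram. It has no caps, since the new corners
  have height $b-1$.

  Let $M\to N$ collapse a box $\Delta$ to a vertex where the lift $s$
  has a cap. The left side of $s$ meets $\partial\Delta$ in an interval
  of height $b$ with no ends in it. No other arc of $\Delta$ has this
  interval on its left, as it would be parallel to~$s$. So a point of
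  $\Delta$ to the left of $s$ and of another arc would have height
  greater than~$b$. Therefore no strand enters the part of $\Delta$ to
  the left of~$s$, and $s$ has a cap at every vertex it meets
  in~$\Delta$. In $M^\flat$ we can then shrink $\Delta$ to exclude~$s$.
  Doing this for all caps, and dropping disks left with fewer than two
  arcs, gives a collapse $M^\flat\to N^\flat$. Its map on edges is
  induced by the original one, so composition is respected.
\end{proof}

\begin{lemma}\label{lem:sides}
  In a diagram of $\cM^\flat$, different sides of a lifted top region
  lie on different lifts of strands.
\end{lemma}

\begin{proof}
  Suppose that a lift $s$ runs along a side $e$ and later along a
  side~$e'$. An arc in the region from $e$ to $e'$, together with a
  segment of~$s$, bounds a disk $\Omega$ on the left of~$s$. Let $x$ be
  the vertex at the head of~$e$. The next side of the region leaves $x$
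  along a lift $s'\ne s$, since there are no caps, and so it enters the
  interior of~$\Omega$. The lift $s'$ must leave $\Omega$, and it cannot
  cross the arc. So it meets $s$ at a point after~$x$, giving a parallel
  bigon.
\end{proof}

Now let $b\ge2$, so that the top regions miss $\partial S$. Their lifts
are simply connected, because every lift of a strand runs to the
boundary or to infinity. Since lifts are embedded, a top region that is
a disk has at least two corners.

\begin{definition}
  A \emph{dissection} of a region is an isotopy class of systems of
  disjoint arcs with ends on the sides, such that
  \begin{itemize}
  \item no arc is isotopic into a side, and no two arcs are isotopic;
  \item each corner is cut off by an arc; and
  \item the remaining pieces are disks.
  \end{itemize}
  (Isotopies keep the ends of the arcs on their sides.) These remaining
  pieces are the \emph{polygons}, and each is bounded by at least three
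  arcs, counted with multiplicity. The one exception is an annulus
  without corners: its dissection has a single arc, and we say it has no
  polygons.
\end{definition}

A bigon also has just one dissection, a single arc cutting off both
corners. In general, shrinking each side to a marked point identifies
dissections with ideal arc systems that cut a marked surface into
polygons. Each boundary circle of this surface has a marked point. Such
systems form a contractible poset under inclusion, by a theorem of
Harer \cite{Har,Hat}; see \cite[Section~3]{Egas} for an account with
boundary. For a disk the poset simply has a least element.

We record a dissection $T$ of all the top regions of $M$ by the set of
pairs of edges in $\tS$ that its arcs join. Let $\cN$ be the category
of pairs $(M,T)$ with $M\in\cM^\flat$. A morphism $(M,T)\to(N,T')$ is a
collapse $\phi$ with $\phi^*T'\subset T$.

\begin{lemma}\label{lem:forget}
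  The forgetful functor $p\colon\cN\to\cM^\flat$ is a homotopy
  equivalence.
\end{lemma}

\begin{proof}
  The fiber over $M$ is a product of contractible posets. Given
  $\phi\colon M\to N$ and $T'$, pull the arcs of $T'$ back to~$M$. By
  Lemma~\ref{lem:sides}, none of them is isotopic into a side. They cut
  the top regions of $M$ into disks, since each piece is either a piece
  of $T'$ without corners or, up to isotopy, a region of a box. Adding
  the corner arcs of $M$ and discarding duplicates gives the least
  dissection containing $\phi^*T'$. This construction is right adjoint
  to the inclusion of the fiber in the comma category $M\backslash p$.
  So $M\backslash p$ is contractible for every~$M$, and Quillen's
  Theorem~A \cite{Q73} applies.
\end{proof}

We lower a pair $(M,T)$ in two steps. First \emph{pinch} each polygon,
by collapsing a disk that covers its middle and reaches just across
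each of its sides. These disks are boxes of type $(m,1)$ by
Lemma~\ref{lem:sides}, so the result $M_T$ is taut by
Lemma~\ref{lem:collapse}. The top regions of $M_T$ are \emph{strips},
one for each arc of~$T$; a strip is a bigon or an annulus without
corners. Then \emph{switch} each strip, by moving each of its two sides
to the position of the other. The height of the strip drops to $b-2$,
and other heights do not change. Call the result $F(M,T)$.

\begin{lemma}\label{lem:lower}
  This defines a functor $F\colon\cN\to\cM[a,b-1]$.
\end{lemma}

\begin{proof}
  After switching, each lift visits the same vertices in the same
  order, so $F(M,T)$ is taut. At a vertex, a switch transposes the
  in-end of one lift with the adjacent out-end of another. In a
  parallel pair, the in-end of one arc is never adjacent to the out-end
  of the other, so no parallel pair is created. Thus $F(M,T)$ is a
  diagram, with heights in $[a,b-1]$.

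  Let $\phi\colon(M,T)\to(N,T')$ be a morphism. Each vertex of $N_{T'}$
  corresponds to a disk in~$M$: either a polygon of~$T'$, or a box of
  $\phi$ extended out to the corner arcs of~$T'$. Every arc of $T'$
  pulls back to an arc of~$T$, so we may do all the pinching for $T$
  inside these disks. This gives a collapse $M_T\to N_{T'}$, in which
  each strip of $N_{T'}$ comes from part or all of a strip of~$M_T$.
  Switching all strips gives a collapse $F(M,T)\to F(N,T')$.

  A lifted edge of $F(M,T)$ is named either by an edge of $M$ that
  bounds no top region, or by an ordered pair of sides joined by an arc
  of~$T$. The new collapse acts on both kinds of names by~$\phi^*$. So
  it depends only on $\phi^*$, and composition is respected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flatten}]
  For $b\ge2$ we have functors
  \[
    \cM[a,b]\longrightarrow\cM^\flat
    \overset{p}{\longleftarrow}\cN
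    \overset{F}{\longrightarrow}\cM[a,b-1].
  \]
  Each is the identity on $\cM[a,b-1]$, and $p$ is a homotopy
  equivalence. So $\cM[a,b-1]$ is a homotopy retract of $\cM[a,b]$.
  Reversing all strands and replacing $h$ by $1-h$ lets us raise $a$ in
  the same way. We arrive at $\cM[0,1]$, where the ends at each vertex
  alternate, so each vertex has a type $(n,k)$. Lemma~\ref{lem:caps} and
  its reverse remove exactly the vertices with $k=2n-1$ and $k=1$,
  leaving the coarse diagrams.
\end{proof}

\section{Building the complex}
\label{sec:complex}

\begin{proposition}\label{prop:poset}
  The poset $\cD$ is non-empty and contractible.
\end{proposition}

To pass between smooth families and the category $\cM$ we use two
standard results.
\begin{itemize}
\item (\cite[Theorem~6.2]{GRW}.) Let $Y_\bullet\to Y_{-1}$ be an
  augmented semi-simplicial space. Suppose that its simplices are the
  tuples of vertices in one fiber that pairwise span edges, and that
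  this is an open condition. Suppose also that every fiber has a
  vertex, that maps from disks to $Y_{-1}$ lift locally through any
  given vertex, and that for any finitely many vertices in a fiber
  there is one that precedes each of them in an edge. Then
  $\|Y_\bullet\|\to Y_{-1}$ is a weak equivalence.
\item (\cite{Sm,EE,ES}.) For a compact connected oriented surface $R$
  other than the sphere, let $G(R)$ be the group of diffeomorphisms of
  the universal cover that commute with deck transformations and fix
  the boundary pointwise. Then $G(R)$ is contractible. It is the
  identity component of $\operatorname{Diff}(R,\partial R)$, or its
  universal cover when $R$ is the torus.
\end{itemize}

\begin{proof}
  Since $\cA$ is non-empty, so is some $\cM[a,b]$, and so is $\cD$ by
  Proposition~\ref{prop:flatten}.

  Let $Y_r$ be the space of tuples $(A,B_0,\dots,B_r)$, where
  $A\in\cA$, each $B_j$ is a finite union of disjoint smooth boxes
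  containing all vertices of~$A$, and
  $B_j\subset\operatorname{int}B_{j+1}$. A choice of boxes for $A$
  remains valid for nearby systems, and tiny disks around the vertices
  lie inside any finitely many given choices. So
  $\|Y_\bullet\|\to\cA$ is a weak equivalence, and $\|Y_\bullet\|$ is
  weakly contractible by Proposition~\ref{prop:straighten}.

  A point of $Y_r$ gives a chain $A/B_0\to\dots\to A/B_r$ in~$\cM$. A
  path in $Y_r$ gives an isomorphism of chains, depending only on its
  homotopy class. So a singular $q$-simplex of $Y_r$ gives a functor
  $[q]\times[r]\to\cM$, compatibly with faces. After replacing each
  $Y_r$ by its singular complex, we obtain a map
  $\|Y_\bullet\|\to|\cM|$.

  Let $Y'_r\subset Y_r$ consist of the components where all the $A/B_j$
  are coarse. We claim that the part of $Y'_r$ over a given chain
  $D_0\le\dots\le D_r$ is weakly contractible. Forget the strands inside
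  $B_0$, and let $Z$ be the space of the remaining data. By isotopy
  extension this is a fibration over~$Z$. By Lemma~\ref{lem:collapse},
  its fiber is a product of spaces $\cA$ for disks, up to the
  contractible choice of jets at the endpoints. So the fiber is weakly
  contractible, by Proposition~\ref{prop:straighten}.

  By Lemma~\ref{lem:poset}, the space $Z$ is a single orbit of $G(S)$,
  and the stabilizer of a point preserves each lifted edge and box. Let
  $K$ be the graph formed by the edges and the boundaries of the boxes.
  The stabilizer acts on the lift of $K$ by reparametrizing its edges,
  and these reparametrizations form a contractible group. So the
  stabilizer is homotopy equivalent to the product of the groups $G(R)$
  over the pieces $R$ of $S$ cut along~$K$. Hence $Z$ is weakly
  contractible, which proves the claim.

  It follows that $\|Y'_\bullet\|\to|\cD|$ is a weak equivalence. Its
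  composite with $|\cD|\to|\cM|$ factors, up to homotopy, through
  $\|Y_\bullet\|$. So every sphere in $|\cD|$ bounds a ball in $|\cM|$.
  The ball lies in some $|\cM[a,b]|$ by compactness, and by
  Proposition~\ref{prop:flatten} the sphere bounds in~$|\cD|$.
\end{proof}

It remains to recognize the cells. For a poset $P$ with a greatest
element, let $P^\circ$ be the rest of~$P$. The next statement is
essentially \cite[Theorem~1.1]{OS}. We derive it here, by the same kind
of induction, to spare the reader the translation.

\begin{proposition}\label{prop:sphere}
  For $3\le k\le2n-3$, the poset $\cD(n,k)^\circ$ is homotopy
  equivalent to $S^{n-4}$.
\end{proposition}

\begin{proof}
  Count the boundary intervals of a region as corners. For
  $k\le 2n-3$, let $\cG^w(n,k)$ be the poset of pairs $(D,T)$, where
  $D\in\cD(n,k)$ and $T$ is a dissection of the white regions, ordered
  as in~$\cN$. For $k\ge3$, define $\cG^b(n,k)$ using the black regions.

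  Pinching identifies $\cG^w(n,k)$ with the poset, under collapse, of
  taut diagrams with heights $0$ and~$1$ whose white regions are strips
  and whose vertices have types $(m,j)$ with $m\ge3$ and
  $1\le j\le2m-3$. The inverse opens up the vertices of type $(m,1)$, by
  the reverse of Lemma~\ref{lem:caps}, and puts an arc across each
  strip. For $\cG^b$ the strips are black and $3\le j\le2m-1$. Switching
  white strips and adding $1$ to all heights turns them into black
  strips. It changes each type $(m,j)$ to $(m,j+2)$, and the
  connectivity likewise. Thus
  \[
    \cG^w(n,k)\cong\cG^b(n,k+2)\qquad(1\le k\le 2n-3).
  \]
  For $3\le k\le2n-3$, both $\cG^w(n,k)$ and $\cG^b(n,k)$ project to
  $\cD(n,k)$, with only the greatest element over the greatest element.
  The proof of Lemma~\ref{lem:forget} therefore gives
  \[
    \cG^b(n,k)^\circ\simeq\cD(n,k)^\circ\simeq\cG^w(n,k)^\circ.
  \]
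  So all these posets are equivalent to $\cG^w(n,1)^\circ$. The only
  taut triple diagram of connectivity $(n,1)$ is the one without
  crossings \cite[Theorem~7]{Thu}. It is also the only coarse diagram,
  since any vertex could be replaced by a taut triple diagram of its
  type. Its white region is an $n$-gon, so $\cG^w(n,1)^\circ$ is the
  face poset of the boundary of the associahedron of dimension $n-3$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:generate}
  and~\ref{thm:contractible}]
  For finite posets with greatest elements, $(P\times Q)^\circ$ is
  homeomorphic to the join $P^\circ*Q^\circ$ \cite[Section~1]{Q78}. So
  Lemma~\ref{lem:poset} and Proposition~\ref{prop:sphere} give
  $|\cD_{<D}|\simeq S^{d(D)-1}$.

  We build $X$ by induction on the length of the longest chain
  below~$D$, together with a map $X\to|\cD|$ that is a homotopy
  equivalence over each finite downward closed subset. When we reach
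  $D$, the subcomplex $X_{<D}$ is equivalent to $S^{d(D)-1}$. Attach a
  cell along a cellular equivalence, and extend the map by sending this
  cell into the cone $|\cD_{\le D}|$. Both $X_{\le D}$ and the cone are
  contractible, so the gluing lemma continues the induction. In the end
  $X\simeq|\cD|$, which is non-empty and contractible. The vertices of
  $X$ are the coarse diagrams with only vertices of type $(3,3)$, that
  is, the taut triple diagrams.
\end{proof}

\section{Minimal diagrams}
\label{sec:minimal}

A parallel bigon in $\tS$ need not embed in $S$, so it is not clear how
to remove it by local moves. We instead bound the number $t(D)$ of
triple points from below by an area.

\begin{proposition}\label{prop:area}
  If $D_0$ and $D$ are triple diagrams with the same primitive
  connectivity and $D_0$ is taut, then $t(D)\ge t(D_0)$.
\end{proposition}

\begin{proof}
  A monogon region can be removed, along with its triple point, by the
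  $1\to0$ move of \cite{Thu}. So assume that $D$ has none. Use a
  homotopy to label the lifts in both diagrams by one set~$E$. In this
  proof, each white interval or circle of $\partial S$ is an
  \emph{extra side} of its region, and the $2n$ endpoints are corners.
  Let $E^+$ consist of $E$ and the lifts of the extra sides.

  The convex set $\tS$ of Section~\ref{sec:straighten} compactifies to
  a closed disk. Each element of $E^+$ has a \emph{source} on its
  boundary circle: the start of an arc, the backward limit of a line,
  or any interior point of an extra side. Only companions share a
  source, and we order them as their backward rays are arranged
  in~$D_0$. This gives a $\Gamma$-invariant cyclic order on~$E^+$. Let
  $\varepsilon(i,j,l)=\pm1$ be the orientation of a triple, and let it
  be $0$ if two entries agree.

  Cut the cyclic order to a linear one, and put
  $\omega=2\sum_{i<j}dx_i\wedge dx_j$ on the space of finitely supported
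  vectors in $\RR^{E^+}$ with sum zero. A triangle whose vertices are a
  translate of $e_i,e_j,e_l$, or of $-e_i,-e_j,-e_l$, has $\omega$-area
  $\varepsilon(i,j,l)$. These values determine $\omega$, so it is
  $\Gamma$-invariant.

  For a lifted region $R$ of $D_0$, let $w(R)\in\ZZ^{E^+}$ be the
  indicator vector of the lifts of strands that have $R$ on their left.
  Carry each coordinate along the homotopy, as we do the height, to
  define $w$ for~$D$. The vectors of the black regions of both diagrams
  differ by finitely supported vectors with sum zero. So they lie in one
  $\Gamma$-invariant affine space $V$, on which $\omega$ is a closed
  invariant form.

  Choose a maximal dissection of each white region of~$D$. If the region
  $R$ has $m$ corners, its polygons are $m-2\chi(R)$ triangles. The dual
  graphs of the dissections join up at the triple points to form a
  graph $K$, with a leg at each endpoint. Its trivalent vertices are the
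  triple points and the triangles, so their number is
  \[
    N_w(D)=t+\bigl(3t+2n-2\chi_w\bigr),
  \]
  where $t=t(D)$ and $\chi_w$ is the sum of the Euler characteristics of
  the white regions.

  Each face of the lift of $K$ contains either one black region $R$, or
  one extra side $i$ of a white region~$R$. Assign it the point $w(R)$
  or $w(R)-e_i$ of $V$, respectively. Define an equivariant map
  $f_D\colon\tS\to V$ that takes these values away from~$K$,
  interpolates linearly across the edges of $K$, and sends a small disk
  around each trivalent vertex onto a triangle. Let $i,j,l$ be the
  incoming strands at a triple point, or the sides of a triangle of the
  dissection, in counterclockwise order. The three surrounding values
  are a translate of $e_i,e_j,e_l$ in the first case and of
  $-e_i,-e_j,-e_l$ in the second. Hence
  \[
    \int_S f_D^*\omega=\sum\varepsilon(i,j,l)\le N_w(D).
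  \]

  For $D_0$ every term is $+1$. At a triple point, the three backward
  rays do not meet again, by tautness. At a triangle, the sides have
  different labels, by Lemma~\ref{lem:sides}. The backward rays from two
  of them are disjoint, because pinching those two sides together gives
  a taut diagram, by Lemma~\ref{lem:collapse}. For an extra side no ray
  is needed. In both cases we have three disjoint paths from the vertex
  to the sources, so the sources are in counterclockwise order.

  The maps $f_D$ and $f_{D_0}$ can be taken to agree on $\partial\tS$,
  and the linear homotopy between them is equivariant. By Stokes'
  theorem the two integrals are equal, so $N_w(D)\ge N_w(D_0)$.
  Reversing the strands gives the same inequality for the count $N_b$
  made with black regions. Euler's formula reads
  $\chi_w+\chi_b=\chi(S)+2t+n$, so
  \[
    N_w+N_b=4t+2n-2\chi(S),
  \]
  and the result follows.
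\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
  Taut diagrams are minimal by Proposition~\ref{prop:area}. Conversely,
  let $D$ be minimal, and let $D_0$ be a taut triple diagram of the same
  connectivity, so that $t(D)=t(D_0)$. If $D$ is not taut, some disk
  $\Delta\subset\tS$ contains a strand that meets itself, or a parallel
  bigon. Surface groups are residually finite, so $\Delta$ embeds in a
  finite cover $S'$ of~$S$. There are no closed strands in $\Delta$, and
  by \cite[Theorem~7]{Thu} we can replace its contents by arcs with the
  same matching and fewer triple points. This gives a triple diagram on
  $S'$ with the same connectivity as the preimage of $D_0$, and fewer
  triple points. The preimage of $D_0$ is taut, so this contradicts
  Proposition~\ref{prop:area}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
  The two diagrams are taut, so once marked they are vertices of~$X$.
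  The 1-skeleton of $X$ is connected. An edge is a coarse diagram with
  one vertex of type $(4,3)$ or $(4,5)$ and otherwise only triple
  points, and its two ends differ by a $\flip$ move.
\end{proof}

\section{Connections and future directions}
\label{sec:connections}

\subsection{Dimer models in higher genus}

Under the usual dictionary \cite{GK,Boc}, triple diagrams encode
bipartite graphs, strands are zig-zag paths, and tautness is the
consistency condition for a dimer model. On the torus, the classes of
the zig-zag paths determine a consistent model up to moves. In higher
genus exactly one more integer is needed.

\begin{corollary}
  Let $S$ be closed of genus at least two. Fix a non-empty finite list
  of primitive homotopy classes of loops, with total homology class
  zero. The taut triple diagrams with these strands fall into infinitely
  many classes under isotopy and $\flip$ moves. Two of them are in the
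  same class if and only if they have the same value of
  $\chi_w-\chi_b$.
\end{corollary}

\begin{proof}
  A height function exists and is unique up to a constant, and
  Theorem~\ref{thm:generate} applies for each constant. By the
  Gauss--Bonnet formula, a triple diagram satisfies
  \[
    \int_S(2h-1)K\,dA+2\int_{\text{strands}}\kappa\,ds
    =2\pi(\chi_w-\chi_b),
  \]
  where $K$ and $\kappa$ are the Gaussian and geodesic curvatures; the
  angle terms cancel because opposite corners have opposite colors. The
  left side is constant under a regular homotopy carrying~$h$, and it
  changes by $4\pi c\chi(S)$ when a constant $c$ is added to~$h$. Any
  two of our diagrams are joined by a path in $\cA$, a space that does
  not depend on the choice of constant. So they have the same
  connectivity exactly when their values of $\chi_w-\chi_b$ agree. Now
  apply Theorem~\ref{thm:flip}.
\end{proof}

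\subsection{Reduction and multiple loops}

In the disk, every triple diagram can be made minimal without ever
adding triple points \cite[Theorem~6]{Thu}. We have not extended this
statement: the proof of Theorem~\ref{thm:minimal} finds a reduction
only in a finite cover.

\begin{question}
  On any surface, can every triple diagram with primitive connectivity
  be made taut by $\flip$ and $1\to0$ moves?
\end{question}

When a loop is a proper power, some of its lifts must form parallel
bigons, and Lemma~\ref{lem:sides} fails. The answer on the torus
\cite{GG} suggests what to expect.

\begin{question}
  If proper powers are allowed, is a minimal diagram determined up to
  $\flip$ moves by its connectivity and the order of the loops that run
  along each oriented closed geodesic?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ang88} S.~Angenent, \emph{The zero set of a solution of a
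  parabolic equation}, J. Reine Angew. Math. \textbf{390} (1988),
  79--96.

\bibitem{Ang91} S.~Angenent, \emph{Parabolic equations for curves on
  surfaces. II. Intersections, blow-up and generalized solutions}, Ann.
  of Math. \textbf{133} (1991), 171--215.

\bibitem{BW} A.~Balitskiy and J.~Wellman, \emph{Flip cycles in plabic
  graphs}, Selecta Math. \textbf{26} (2020), arXiv:1902.01530.

\bibitem{Boc} R.~Bocklandt, \emph{A dimer ABC}, Bull. Lond. Math. Soc.
  \textbf{48} (2016), arXiv:1510.04242.

\bibitem{EE} C.~J. Earle and J.~Eells, \emph{A fibre bundle description
  of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969),
  19--43.

\bibitem{ES} C.~J. Earle and A.~Schatz, \emph{Teichm\"uller theory for
  surfaces with boundary}, J. Differential Geom. \textbf{4} (1970),
  169--185.

\bibitem{Egas} D.~Egas Santander, \emph{Comparing fat graph models of
  moduli space}, arXiv:1508.03433.

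\bibitem{Gal} P.~Galashin, \emph{Plabic graphs and zonotopal tilings},
  Proc. Lond. Math. Soc. \textbf{117} (2018), arXiv:1611.00492.

\bibitem{GG} P.~Galashin and T.~George, \emph{Move-reduced graphs on a
  torus}, arXiv:2212.12962.

\bibitem{GRW} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli
  spaces of high-dimensional manifolds}, Acta Math. \textbf{212}
  (2014), 257--377.

\bibitem{Gon} A.~B. Goncharov, \emph{Ideal webs, moduli spaces of local
  systems, and 3d Calabi--Yau categories}, arXiv:1607.05228.

\bibitem{GK} A.~B. Goncharov and R.~Kenyon, \emph{Dimers and cluster
  integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46}
  (2013), 747--813.

\bibitem{dGS} M.~de Graaf and A.~Schrijver, \emph{Making curves
  minimally crossing by Reidemeister moves}, J. Combin. Theory Ser.~B
  \textbf{70} (1997), 134--156.

\bibitem{Gray} M.~A. Grayson, \emph{Shortening embedded curves}, Ann.
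  of Math. \textbf{129} (1989), 71--111.

\bibitem{Har} J.~L. Harer, \emph{The virtual cohomological dimension of
  the mapping class group of an orientable surface}, Invent. Math.
  \textbf{84} (1986), 157--176.

\bibitem{HS} J.~Hass and P.~Scott, \emph{Shortening curves on
  surfaces}, Topology \textbf{33} (1994), 25--43.

\bibitem{Hat} A.~Hatcher, \emph{On triangulations of surfaces},
  Topology Appl. \textbf{40} (1991), 189--194.

\bibitem{KW} Y.~Kodama and L.~Williams, \emph{KP solitons and total
  positivity for the Grassmannian}, Invent. Math. \textbf{198} (2014),
  637--699.

\bibitem{LP} T.~Lam and A.~Postnikov, \emph{Polypositroids},
  arXiv:2010.07120.

\bibitem{Liao} Y.~Liao, \emph{Elementary moves on ideal webs, local
  monodromies on Hitchin fibrations, and tropical mutations on $K_0$
  groups}, arXiv:2610.35898.

\bibitem{OS} J.~A. Olarte and F.~Santos, \emph{Hypersimplicial
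  subdivisions}, Selecta Math. \textbf{28} (2022), arXiv:1906.05764.

\bibitem{Pos06} A.~Postnikov, \emph{Total positivity, Grassmannians,
  and networks}, arXiv:math/0609764.

\bibitem{Pos18} A.~Postnikov, \emph{Positive Grassmannian and
  polyhedral subdivisions}, Proc. ICM 2018, arXiv:1806.05307.

\bibitem{Q73} D.~Quillen, \emph{Higher algebraic $K$-theory. I},
  Lecture Notes in Math. \textbf{341}, Springer, 1973, 85--147.

\bibitem{Q78} D.~Quillen, \emph{Homotopy properties of the poset of
  nontrivial $p$-subgroups of a group}, Adv. Math. \textbf{28} (1978),
  101--128.

\bibitem{Sm} S.~Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc.
  Amer. Math. Soc. \textbf{10} (1959), 621--626.

\bibitem{Thu} D.~P. Thurston, \emph{From dominoes to hexagons}, Proc.
  Centre Math. Appl. Austral. Nat. Univ. \textbf{46} (2017), 399--414,
  arXiv:math/0405482.

\end{thebibliography}
\end{document}
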